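# Smooth transfer and the Hecke fundamental lemma for the Jacquet–Mao relative trace formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jacquet conjectured that orthogonal periods on $\mathrm{GL}_n$ detect lifts from the metaplectic double cover. The relative trace formula of Jacquet and Mao requires a comparison of Kloosterman integrals on symmetric matrices with Kloosterman integrals on the cover. For every $n$, we prove smooth transfer over every nonarchimedean local field of characteristic $\ne2$. We also prove the fundamental lemma for the whole spherical Hecke algebra in every odd residue characteristic.

## 1. Introduction

Let $F$ be a nonarchimedean local field of characteristic $\neq 2$, with integers $\mathcal O$, uniformizer $\varpi$, residue field $\mathbb F_q$ and Hilbert symbol $(\,,)$. Fix a nontrivial additive character $\psi$ and its self-dual measure. Let $\gamma$ be the Weil index, normalized by $\gamma(1)=1$.

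Let $G=\mathrm{GL}_n(F)$, with diagonal torus $T$ and upper and lower unipotent subgroups $N,\bar N$. Put $\theta(u)=\theta({}^tu)=\psi(\sum u_{i,i+1})$ for $u\in N$. Let $X\subset G$ be the set of symmetric matrices. Let $\tilde G$ be the Kazhdan–Patterson double cover, with the section $s:T\to\tilde G$ of §2.2. For $\Phi\in C_c^\infty(X)$, genuine $f\in C_c^\infty(\tilde G)$ and $a\in T$, put
$$I(a,\Phi)=\int_N\Phi({}^tuau)\theta(u)^2du,\qquad J(a,f)=\int_{\bar N\times N}f(\bar u\,s(a)u)\theta(\bar u)\theta(u)\,d\bar u\,du .$$
We say that $\Phi$ and $f$ *match*, written $\Phi\leftrightarrow f$, if for all $a\in T$
$$I(a,\Phi)=\tau(a)J(a,f),\qquad \tau(a)=\tau_n(a)=\prod_{i=1}^n\big(|a_i|^{1/2}\gamma(a_i)\big)^{n-i}.$$

**Theorem A.** *In every residue characteristic, including $2$:*

1. *Every $\Phi$ matches some $f$, and every $f$ matches some $\Phi$.*
2. *For each relevant orbit $x$ (see §2.3) there is a constant $\tau(x)\ne0$ such that $I(x,\Phi)=\tau(x)J(x,f)$ for all matching pairs.*

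Now let $q$ be odd and let $\psi$ have conductor $\mathcal O$. Then $K=\mathrm{GL}_n(\mathcal O)$ lifts to $\tilde G$; give it volume $1$. Let $\Phi_0=1_{X\cap K}$, and let $f_0$ be the unit of the genuine spherical Hecke algebra.

Put $\delta(a)=\prod|a_i|^{n+1-2i}$ and $|\lambda|=\sum\lambda_i$. The Satake transform of a spherical Hecke function is $Sh(\lambda)=\delta(\varpi^\lambda)^{-1/2}\int_Nh(u\varpi^\lambda)du$; on $\tilde G$ use $s(\varpi^\lambda)$. The Satake isomorphisms ([FK], [GG]) give a unique homomorphism $h\mapsto\tilde h$ from the Hecke algebra of $G$ to that of $\tilde G$ with
$$S\tilde h(2\lambda)=q^{-(n-1)|\lambda|/2}Sh(\lambda),\qquad S\tilde h=0\ \text{ off }2\mathbb Z^n.$$
This is the Shimura correspondence up to a twist, which disappears if $\tau$ is replaced by $\tau|\det|^{-(n-1)/4}$. The Hecke algebras act by
$$(h\Phi)(x)=\int_Gh(g)\Phi({}^tgxg)dg,\qquad(\tilde hf)(g)=\int_G\tilde h(g')f(gg')dg'.$$

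**Theorem B.** *If $q$ is odd, then $h\Phi_0\leftrightarrow\tilde hf_0$ for every spherical Hecke function $h$.*

For even $n$ the map $h\mapsto\tilde h$ is onto. For odd $n$ the genuine Hecke algebra has one more generator, the central element $s(\varpi1_n)$. It is covered by the immediate implication $\Phi\leftrightarrow f\Rightarrow\Phi(z\,\cdot)\leftrightarrow\tau(z1_n)f(\cdot\,s(z1_n))$.

### Previous results

- Jacquet [J1] treated $n=2$.
- For the *unit* element, Mao [Ma] proved the fundamental lemma for $n=3$. Do proved it for all $n$ in positive characteristic [D1], and in characteristic $0$ for sufficiently large residue characteristic $p$ (see [D2, §1]). Their transfer factors have the same shape as ours; signs depend on the lift of $T$ and the normalization of $\psi$.
- Do [D2] proved A(2), with explicit constants, in characteristic $0$ for $p>2n+1$.
- Offen [O] proved a Fourier inversion formula on the symmetric side, as a step towards smooth transfer.
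- Smooth transfer and the Hecke fundamental lemma are discussed as open problems in [Z]. Very recently Mao and Wan [MW2, §1.5] stated that their spectral method for a different comparison can be used for this fundamental lemma. They give no proof for this case and make no claim about smooth transfer.

To my knowledge, Theorem A(1) is new for general $n$, and this is the first proof of Theorem B for general $n$. We do not assume the unit case; we obtain it for all odd $p$. Theorem A(2) removes Do's restrictions, although we do not put its constants in closed form. Archimedean transfer and Jacquet's global conjecture are not proved here.

### Method

Frechette, Friedberg and Gustafsson [FFG], following [BBL], compute Whittaker functions by turning intertwining integrals into explicit operators on the torus. These operators generate a Hecke algebra action, and everything is reduced by recursion to an easy base case. Our argument for Kloosterman integrals has a similar outline.

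Our operator $Q$ is the intertwining integral of a Coxeter element, twisted by $\theta$. On the linear group it is the familiar kernel of the $\mathrm{GL}_n\times\mathrm{GL}_1$ functional equation. On the cover, we show that it induces the same torus operator as the Fourier transform on symmetric matrices. A quadratic expression in $Q$ then generates the Hecke action, and a Hecke recursion reduces the unit to a degenerate base case.

Deducing transfer from a Fourier compatibility is Jacquet's idea [J2]. Mao and Wan [MW1] generate a Hecke algebra from the homogeneous parts of a gamma factor, as we do in §5.

## 2. Preliminaries

### 2.1. Weil indices

We have $\gamma(tt')=\gamma(t)\gamma(t')(t,t')$, $\gamma(t^2)=1$ and $\gamma(t)^2=(t,-1)$. For a symmetric matrix $S$ congruent to $\mathrm{diag}(t_1,\dots,t_d)$, put $\gamma(S)=\prod\gamma(t_i)$ and $S[v]=vS\,{}^tv$. Weil's formula [W] says that, over any sufficiently large lattice,
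$$\int\psi(S[v]+2v\cdot\ell)\,dv=\kappa^d\gamma(S)|\det S|^{-1/2}\psi(-S^{-1}[\ell]),\tag{1}$$
where $\kappa\neq0$ depends only on $\psi$.

In the setting of Theorem B, $\kappa=1$ and $\gamma=1$ on units. Moreover $\sum_{\zeta\in\mathbb F_q^\times}\eta(\zeta)\psi(\zeta/\varpi)=q^{1/2}\gamma(\varpi)$, where $\eta(\zeta)=(\zeta,\varpi)$.

### 2.2. The cover

Pull back the metaplectic double cover of $\mathrm{SL}_{n+1}(F)$ along $g\mapsto\mathrm{diag}(g,\det g^{-1})$, and twist the product by $(\det g,\det g')$. The result is $\tilde G$ [KP].

Unipotent subgroups lift uniquely, compatibly with conjugation. Let $u_i(t)$ and $\bar u_i(t)$ be the lifts of $1+tE_{i,i+1}$ and $1+tE_{i+1,i}$. Put $r_i(t)=u_i(t)\bar u_i(-1/t)u_i(t)$, and let $e_i(t)$ be the Steinberg element $h_{i,n+1}(t)$. The Steinberg relations [Mi, §9] give the following facts.

- Each $e_i$ is a homomorphism lifting the $i$-th diagonal entry, and $r_i(t)r_i(-1)=e_{i+1}(1/t)e_i(t)$.
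- The preimage of a diagonal block $\mathrm{GL}_r$ is $\tilde G_r$. Elements $g,g'$ of disjoint blocks have commutator $(\det g,\det g')$.
- The section $s(a)=e_n(a_n)\cdots e_1(a_1)$ satisfies $s(a)s(b)=\prod_{i<j}(a_i,b_j)\,s(ab)$.
- Transposition lifts to an anti-involution $*$ fixing every $e_i(t)$. Indeed, its lift for $\mathrm{SL}_{n+1}$ multiplies $h_{ij}(t)$ by $(t,-1)$, and we correct this by $(\det,-1)$.
- For odd $q$, the lift of $K$ is generated by the $u_i(\mathcal O)$, $\bar u_i(\mathcal O)$ and $e_i(\mathcal O^\times)$.

From $e_i(t)r_i(1)e_i(t)^{-1}=r_i(t)$ and $\bar u_i(t)=u_i(1/t)r_i(-1/t)u_i(1/t)$ we obtain
$$\begin{aligned}r_i(1)e_i(t)r_i(1)^{-1}&=(t,-1)e_{i+1}(t),\\ r_i(1)\bar u_i(t)&=\bar u_i(-1/t)\,e_i(t)e_{i+1}(1/t)\,u_i(1/t).\end{aligned}\tag{2}$$

### 2.3. Orbits

Put $\mathcal X=C_c^\infty(X)$. Let $\mathcal W$ be the space of smooth genuine functions on $\tilde G$ with compact support modulo $\bar N$ and $W(\bar ug)=\theta(\bar u)^{-1}W(g)$. The map $f\mapsto W_f=\int f(\bar u\,\cdot)\theta(\bar u)d\bar u$ is onto $\mathcal W$, and
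$$J(a,f)=J(a,W_f):=\int_NW_f(s(a)u)\theta(u)du.$$
We use $f$ and $W_f$ interchangeably. Let $\mathcal X^+$ and $\mathcal W^+$ consist of the functions that lie in $\mathcal X$ and $\mathcal W$ after multiplication by any $\chi(\det)$ with $\chi\in C_c^\infty(F^\times)$. Orbital integrals and matching make sense for them.

Let $\Delta_i$ be the $i$-th leading principal minor, $\varepsilon_i$ the standard column vectors, and $w_r$ the antidiagonal permutation matrix of size $r$. An orbit of $N$ or $\bar N\times N$ is *relevant* if the character in the orbital integral is trivial on stabilizers. We use three standard facts.

**(O1)** If $g=\bar uau$, then $u_{il}$ is an $i\times i$ minor from the first $i$ rows of $g$, divided by $\Delta_i(a)$. The same holds for $\bar u_{li}$ with columns. Minors from the first $i$ rows are left $\bar N$-invariant.

**(O2)** In both $X$ and $G$, the relevant orbits are represented by $x=\mathrm{diag}(z_1w_{n_1},\dots,z_lw_{n_l})$ with $z_i\in F^\times$ ([Ma, Theorem 1], [D2, §1]). Integration over these closed orbits defines $I(x,\Phi)$ and $J(x,f)$, once invariant measures and a lift of $x$ are chosen.

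**(O3)** (Localization, [BZ, §6].) Let $Y$ be a closed stable subvariety. Suppose the orbital integrals of a test function vanish on all relevant orbits in $Y$. Then the function can be made to vanish on $Y$ by subtracting finitely many functions $\vartheta(u)\varphi^u-\varphi$. Here $\vartheta$ is the character of the acting group and $\varphi^u$ is the translate of a test function $\varphi$. This subtraction changes no orbital integral.

## 3. The operator $Q$

For $c\in F^{n-1}\times F^\times$ define
$$C(c)=e_n(c_n)\cdot r_{n-1}(1)\bar u_{n-1}(c_{n-1})\cdots r_1(1)\bar u_1(c_1).$$
Its matrix has first column $(c_1,-c_2,c_3,\dots)$, ones on the superdiagonal and zeros elsewhere. Its determinant is $c_n$. Moving the unipotent factors to the right gives $C(c)=C(0,\dots,0,c_n)\bar u(c)$, where $\bar u(c)\in\bar N$ differs from $1$ only in the first column.

**Lemma 1.** *Let $n\ge2$, $t=c_1\ne0$ and $c'=(c_2,\dots,c_n)/t$. Let $C'$ denote $C$ for the lower right block of size $n-1$. Then*
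$$C(c)=(t,-1)^{n-1}\,\bar v\,C'(c')\,e_1(t)\,u_1(1/t),$$
*where $\bar v\in\bar N$ has first column $(1,-c_1',c_2',\dots)$ and otherwise agrees with $1$.*

*Proof.* By (2), $C(c)=(t,-1)\,C'(tc')\,\bar u_1(-1/t)\,e_2(1/t)e_1(t)u_1(1/t)$. Moving $\bar u_1(-1/t)$ to the left produces $\bar v$. Applying the first identity of (2) $n-2$ times gives $C'(tc')e_2(1/t)=(t,-1)^{n-2}C'(c')$. ∎

For $W\in\mathcal W$ put
$$QW(g)=\int_{F^n}W(C(c)g)\psi(c_1)\,dc .$$
On the support of $W$, $\det g$ lies in a compact subset of $F^\times$ and $g^{-1}\varepsilon_n$ is bounded. Also
$$C(c)^{-1}\varepsilon_n=\pm c_n^{-1}\,{}^t(1,-c_1,\dots,\pm c_{n-1}).\tag{3}$$
Hence the integrand has compact support in $c$, locally uniformly in $g$. For $n\geq 2$ let $P_t(g)=\int W(C(t,c_2,\dots,c_n)g)\,dc_2\cdots dc_n$, so that $QW=\int P_t\,\psi(t)dt$.

**Lemma 2.** *When $\det g$ is confined to a compact subset of $F^\times$, the functions $P_t$ are supported in one set that is compact modulo $\bar N$. Moreover $QW\in\mathcal W^+$.*

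*Proof.* The element $C(0,\dots,0,c_n)$ conjugates the lower right copy of $\bar N_{n-1}$ to the upper left copy and preserves $\theta$. Treating this subgroup and the first column separately gives
$$P_t(\bar ug)=\psi(\bar u_{21})\theta(\bar u)^{-1}P_{t+\bar u_{21}}(g).$$
So $QW$ has the required equivariance. It remains to bound $d\in T$ when $P_t(s(d)k)\ne0$ and $k$ lies over $\mathrm{GL}_n(\mathcal O)$.

Equivariance under $\bar u_i(F)$ and smoothness give $|d_{i+1}|\ll|d_i|$ for $2\le i<n$. The first coordinate in (3) gives $|d_1|\gg1$.

Scaling $c_n$ by $\zeta$ multiplies $C(c)$ on the left by $e_n(\zeta)$. So in the definition of $P_t$ we may replace $W$ by its average $W'$ under such left translations, with $\zeta$ in a small open subgroup of $\mathcal O^\times$. For $g=\bar ug_0$ with $g_0$ in a fixed compact set,
$$W(e_n(\zeta)g)=\psi\big((1-\zeta)\bar u_{n,n-1}\big)W(g).$$
Thus $\bar u_{n,n-1}$, and hence $g^{-1}\varepsilon_{n-1}$, is bounded on the support of $W'$. Since $C(c)^{-1}\varepsilon_{n-1}=\varepsilon_n$, we get $|d_n|\gg1$. So all $|d_i|\gg1$, and the determinant condition confines $d$ to a compact set. ∎

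On the symmetric side put $\hat\Phi(\xi)=\int_{\mathrm{Sym}_n}\Phi(y)\psi(\operatorname{tr}y\xi)\prod_{i\le j}dy_{ij}$ and $\mathcal F\Phi(x)=\hat\Phi(x^{-1})$. Define
$$Q\Phi=\sigma_n^{-1}\mathcal F\Phi\in\mathcal X^+,\qquad\sigma_n(x)=\kappa^{n(n-1)/2}|\det x|^{(n+1)/2}\gamma(x)^n\gamma(\det x)^{-1}.$$

For $\epsilon\in\{0,1\}$, define $I^\epsilon$ and $J^\epsilon$ by replacing $\theta$ on $N$ with $\theta^\epsilon$. The character of $\bar N$ is unchanged. Put $\Omega^\epsilon(a,\Phi)=\tau(a)^{-1}I^\epsilon(a,\Phi)$ and $\Omega^\epsilon(a,W)=J^\epsilon(a,W)$.

**Proposition 3.** *For $V$ in either $\mathcal X$ or $\mathcal W$,*
$$\Omega^\epsilon(a,QV)=\int\!\cdots\!\int\Omega^\epsilon(ta,V)\prod_{i=1}^nk_i(t_i)\,dt_n\cdots dt_1,\tag{4}$$
*as an iterated integral, where $a_{n+1}=0$ and*
$$k_i(t)=|t|^{n-i}\,\big(t,(-1)^{n-i}a_{i+1}\cdots a_n\big)\,\psi\Big(t-\epsilon\frac{a_{i+1}}{ta_i}\Big).$$
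*In particular, $\Phi\leftrightarrow W$ implies $Q\Phi\leftrightarrow QW$.*

*Proof.* The case $n=1$ is the definition. For $n\ge2$ write $a=(a_1,a')$. Let $u[v]\in N$ have first row $(1,v)$ and otherwise agree with $1$.

*The cover.* For $b\in F^\times$ and $g$ in the lower right block put
$$W_b(g)=\int W(g\,e_1(b)u[v])\psi(\epsilon v_1)dv.$$
Then $W_b\in\mathcal W_{n-1}$ and $J^\epsilon((b,a'),W)=J^\epsilon(a',W_b)$. If $g_{1*}$ is the first row of $g$, then
$$e_1(t)u_1(1/t)\,g\,e_1(a_1)u[v]=(t,\det g)\,g\,e_1(ta_1)\,u[v+g_{1*}/(ta_1)].$$
For $t\ne0$, Lemma 1 therefore gives
$$\int P_t(ge_1(a_1)u[v])\psi(\epsilon v_1)dv=|t|^{n-1}(t,(-1)^{n-1}\det g)\,\psi\Big(\frac{-\epsilon g_{11}}{ta_1}\Big)\,Q(W_{ta_1})(g).$$
The integrals over $v$ and $c'$ can be exchanged here, because the first row of the argument of $W$ bounds $v$, and then (3) bounds $c'$.

By Lemma 2, (O1) and (3), the function $(t,u)\mapsto P_t(s(a)u)$ has compact support in $F\times N$. Fubini's theorem gives
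$$J^\epsilon(a,QW)=\int k_1(t)\,J^\epsilon(a',Q(W_{ta_1}))\,dt,\tag{5}$$
and (4) follows by induction.

*Symmetric matrices.* This is a recursive form of Offen's formula [O]. For $y\in X_{n-1}$ put
$$\Phi_b(y)=\int\Phi({}^tu[v]\,\mathrm{diag}(b,y)\,u[v])\psi(2\epsilon v_1)dv.$$
Then $(\mathcal F\Phi)_{a_1}(y)=H(1/a_1,y)$, where
$$H(\beta,y)=\int\hat\Phi\begin{pmatrix}\beta+y^{-1}[v]&-vy^{-1}\\-y^{-1}\,{}^tv&y^{-1}\end{pmatrix}\psi(2\epsilon v_1)\,dv .$$
When $\det y$ is confined to a compact subset of $F^\times$, $H$ is locally constant with compact support. So is $\check H(b,y)=\int H(\beta,y)\psi(-b\beta)d\beta$. For $b\neq0$, Fourier inversion in the $(1,1)$ entry gives
$$\check H(b,y)=|b|^{n-1}\int\Big(\int\Psi(w)\,\psi\big(by^{-1}[v-w]+2\epsilon v_1\big)dw\Big)dv,$$
where $\Psi(w)=\int\Phi({}^tu[w]\mathrm{diag}(b,y')u[w])\psi(\operatorname{tr}y'y^{-1})dy'$.

Both $\Psi$ and the inner integral have compact support. Restrict $v$ to a large lattice, exchange the integrals and use (1). With $\rho(b)=(|b|^{1/2}\gamma(b))^{n-1}$, the result is
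$$\check H(b,y)=\kappa^{n-1}|\det y|^{1/2}\gamma(y)\,\rho(b)\,(b,\det y)\,\psi(-\epsilon y_{11}/b)\,\mathcal F(\Phi_b)(y).$$
Invert the transform in $b$ and integrate over the orbit of $a'$:
$$I^\epsilon(a,\mathcal F\Phi)=\kappa^{n-1}|\det a'|^{1/2}\gamma(a')\int\rho(b)(b,\det a')\,\psi\Big(\frac b{a_1}-\frac{\epsilon a_2}b\Big)I^\epsilon(a',\mathcal F(\Phi_b))\,db .$$
Now $\rho(b)^2=|b|^{n-1}(b,-1)^{n-1}$, and the definitions give
$$\frac{\sigma_n(a)\tau_n(a)}{\sigma_{n-1}(a')\tau_{n-1}(a')}=\kappa^{n-1}|\det a'|^{1/2}\gamma(a')\,|a_1|^n\,(a_1,(-1)^{n-1}\det a').$$
Substituting $b=ta_1$ yields (5) for $\Omega^\epsilon$, with $\rho(b)^{-1}\Phi_b$ in place of $W_b$. Since $\Omega^\epsilon(a',\rho(b)^{-1}\Phi_b)=\Omega^\epsilon((b,a'),\Phi)$, induction gives (4). ∎

## 4. Proof of Theorem A

We prove both parts by induction; $n=1$ is trivial. Let $n\geq2$. On either side let $Z=\{\Delta_1=\dots=\Delta_{n-1}=0\}$.

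**Step 1: descent.** For $0<r<n$ let $U_r\subset N$ be the unipotent radical of type $(r,n-r)$. Put
$$\Phi^r(x',x'')=\int_{U_r}\Phi({}^tu\,\mathrm{diag}(x',x'')u)\theta(u)^2du,$$
$$f^r(g',g'')=\int_{\bar U_r\times U_r}f(\bar ug''g'u)\theta(\bar u)\theta(u)\,d\bar u\,du.$$
By block Gauss decomposition, these maps send the test functions supported in $\{\Delta_r\ne0\}$ onto the tensor products of the test function spaces of the two blocks. They preserve orbital integrals at block diagonal elements. Moreover
$$\tau_n(a',a'')=\tau_r(a')\tau_{n-r}(a'')\big(|\det a'|^{1/2}\gamma(a')\big)^{n-r}.$$
The last factor extends to a nowhere vanishing, locally constant, $N_r$-invariant function on $X_r$. Applying the induction hypothesis to one block at a time gives two conclusions.

(a) A function supported off $Z$, on either side, matches a function supported off $Z$. For this, use a partition of unity.

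(b) Part (2) holds for every relevant $x$ outside $Z$. For this, multiply a matching pair by a cutoff in $\Delta_r$. For $x_{z,b}=\mathrm{diag}(zw_{n-1},b)$, lifted as $e_n(b)$ times a fixed lift of $zw_{n-1}$, the constant does not depend on $b$.

**Step 2: the most singular orbits.** By (O2), the relevant orbits in $Z$ are those of $zw_n$. Put $\ell_\Phi(z)=I(zw_n,\Phi)$ and $\ell_W(z)=J(zw_n,W)=W(g_z)$, where $g_z$ is a continuous lift of $zw_n$.

The union of these orbits is closed and is the product of $F^\times$ with an affine space. So $\ell$ maps each of $\mathcal X,\mathcal W$ onto $C_c^\infty(F^\times)$. By (O3), a function with $\ell=0$ has the same orbital integrals as one supported off $Z$.

We claim that
$$\ell_{QW}(z)=|z|^{-1}\int J(x_{z,b},W)\,db,\qquad\ell_{Q\Phi}(z)=\alpha(z)\int I(x_{z,b},\Phi)\,db,\tag{6}$$
where $\alpha$ is locally constant and nowhere zero. The second formula holds for all Schwartz functions $\Phi$ on $\mathrm{Sym}_n$.

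For the first, $C(c)g_z=e_n(\pm zc_n)\,g_z'\,u$. Here $g_z'$ is a lift of $zw_{n-1}$ independent of $c$, and $u\in U_{n-1}$ has last column $(\pm c_{n-1},\dots,-c_2,c_1,1)$. Since $\theta(u)=\psi(c_1)$, the formula follows.

For the second, the inverses $\xi$ of the points ${}^tu\,zw_nu$ fill the affine space of symmetric matrices with $\xi_{ij}=0$ for $i+j>n+1$ and $\xi_{ij}=1/z$ for $i+j=n+1$. On it, $\theta(u)^2=\psi(-z\sum_{i+j=n}\xi_{ij})$. By Fourier inversion, $\ell_{\mathcal F\Phi}(z)$ is a nonzero multiple of
$$\int\Phi(y)\,\psi\Big(z^{-1}\sum_{i+j=n+1}y_{ij}\Big)dy,$$
taken over $y_{ij}=0$ for $i+j<n$ and $y_{ij}=z$ for $i+j=n$. This domain is the union over $b$ of the orbits of $x_{z,b}$, and the character is $\theta^2$ on each orbit. This proves (6).

**Step 3: part (1).** Let $\Phi_1$ run over the functions supported in $\{\Delta_{n-1}\ne0\}$. By Step 1 and the surjectivity of $\ell$ in rank $n-1$, the function $I(x_{z,b},\Phi_1)$ runs over all of $C_c^\infty(F^\times\times F^\times)$. Given $\Phi$, formula (6) therefore lets us choose $\Phi_1$ with $\ell_{Q\Phi_1}=\ell_\Phi$. Choose $W_1\leftrightarrow\Phi_1$ by (a).

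For a suitable cutoff $\chi$, the function $\Phi-\chi(\det)Q\Phi_1$ has $\ell=0$. So it has a transfer by (a). Also $\chi(\det)Q\Phi_1\leftrightarrow\chi(\det)QW_1$ by Proposition 3. Hence $\Phi$ has a transfer. The same argument works starting from $W$.

**Step 4: part (2).** We first show that $\Phi\leftrightarrow0$ implies $\ell_\Phi=0$. Write $\Phi=\mathcal F\Phi'$ with $\Phi'$ Schwartz on $\mathrm{Sym}_n$, and put $\Phi^\iota(x)=\Phi(w_nx^{-1}w_n)$. The involution $\iota$ exchanges the diagonal orbital integrals for $\psi$ and $\bar\psi$. Also $(\Phi')^\iota$ is a constant multiple of $\mathcal F_{\bar\psi}(\Phi^\iota)$. So Proposition 3 gives $\Phi'\leftrightarrow0$. Then (b) and (6) give $\ell_\Phi=0$.

Next, (b) and (6) provide constants $\tau(zw_n)\neq0$ such that $\ell_{Q\Phi_1}(z)=\tau(zw_n)\ell_{QW_1}(z)$ whenever $\Phi_1\leftrightarrow W_1$.

Let $\Phi\leftrightarrow W$. As in Step 3, choose $\Phi_1\leftrightarrow W_1$ and $\chi$ such that $W-\chi(\det)QW_1$ has $\ell=0$. This difference matches some $\Phi_2$ supported off $Z$. Then $\Phi-\chi(\det)Q\Phi_1-\Phi_2\leftrightarrow0$, so it has $\ell=0$. Hence $\ell_\Phi(z)=\tau(zw_n)\ell_W(z)$. ∎

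## 5. The operator $Q$ generates the Hecke action

From now on $q$ is odd and $\psi$ has conductor $\mathcal O$. Let $\Lambda=\{\lambda\in\mathbb Z^n:\lambda_1\le\dots\le\lambda_n\}$. The space $\mathcal W^K$ has a basis $W_\lambda$, $\lambda\in\Lambda$, where $W_\lambda$ is supported over $\bar N\varpi^\lambda K$ and $W_\lambda(s(\varpi^\lambda))=1$. The next lemma plays the role of the volume computation in [FFG, §3].

**Lemma 4.**

(a) *$J^\epsilon(a,W_\lambda)=0$ unless $\operatorname{val}\Delta_i(a)\ge\lambda_1+\dots+\lambda_i$ for all $i$, with equality for $i=n$. Also $J^\epsilon(\varpi^\lambda,W_\lambda)=1$. Hence $W\in\mathcal W^K$ is determined by the values $J^\epsilon(\varpi^\lambda,W)$, $\lambda\in\Lambda$.*

(b) *$\Omega^0$ is injective on $\mathcal X^K$.*

*Proof.* (a) On $\bar N\varpi^\lambda K$, the least valuation of an $i\times i$ minor from the first $i$ rows is $\lambda_1+\dots+\lambda_i$. This gives the support. For $a=\varpi^\lambda$ it forces $u\in N(\mathcal O)$, by (O1). The last assertion follows by triangularity.

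(b) Every $K$-orbit in $X$ contains a diagonal matrix $a$ with $\operatorname{val}a=\lambda\in\Lambda$, and $\lambda$ is its elementary divisor type. For $\Phi\ne0$, choose such an $a$ in the support with $\lambda$ lexicographically least. The type of ${}^tuau$ has partial sums at most those of $\lambda$. If ${}^tuau$ lies in the support, its type is therefore $\lambda$, and $u\in N(\mathcal O)$ by (O1). So $I^0(a,\Phi)=\Phi(a)\ne0$. ∎

Put $\phi(t)=|t|^{-1/2}\gamma(t)^{-1}$. We need a rank one identity of Salié type.

**Lemma 5.** *If $g\in C_c^\infty(F^\times)$ is invariant under squares of units, then*
$$\iint_{\operatorname{val}t,\ \operatorname{val}t'\ge-1}g(tt')\phi(t')\psi(t+t')\,dt\,dt'=\int g(r^2)\psi(2r)\,dr .$$

*Proof.* A $(1+\varpi\mathcal O)$-invariant function integrates to zero against $\psi$ on any shell of valuation $\le-2$. So we may drop the restriction on $t$, integrate over $t$, and then drop the restriction on $t'$. With $\xi=1/t'$ the left side becomes
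$$\int\hat g(\xi)\,\gamma(-\xi)|\xi|^{-1/2}\psi(1/\xi)\,d\xi.$$
For large $R$, the right side is $\int\hat g(\xi)\int_{|r|\le R}\psi(-\xi r^2+2r)\,dr\,d\xi$. The inner Gauss integral has absolute value at most $|\xi|^{-1/2}$. Apply (1) and dominated convergence. ∎

**Proposition 6.** *If $\Phi\in\mathcal X^K$ matches $W\in\mathcal W^K$, then $h\Phi\leftrightarrow\tilde hW$ for all $h$.*

*Proof.* Let monomials $z^\lambda$ act on functions on $T$ by
$$(z^\lambda\Omega)(a)=\delta(\varpi^\lambda)\,q^{-(n-1)|\lambda|/2}\,\Omega(a\varpi^{2\lambda}).$$
The Iwasawa decomposition gives
$$I^0(a,h\Phi)=\sum_\lambda Sh(\lambda)\delta(\varpi^\lambda)^{1/2}I^0(a\varpi^{2\lambda},\Phi),$$
$$J^0(a,\tilde hW)=\sum_\lambda S\tilde h(2\lambda)\delta(\varpi^{\lambda})J^0(a\varpi^{2\lambda},W).$$
Thus $h$ and $\tilde h$ both act on $\Omega^0$ by the symmetric Laurent polynomial $\sum Sh(\lambda)z^\lambda$. Let $\mathcal A$ be the algebra of those polynomials for which the proposition holds. It contains $(z_1\cdots z_n)^{\pm1}$, which act by central translations.

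For $\varphi\in C_c^\infty(F^\times)$ define $Q^\varphi V$ to equal $Q\big(\varphi(\det(\cdot)/d)V\big)$ on each fibre $\det=d$. It preserves $\mathcal X$, $\mathcal W$ and matching. It satisfies (4) with the extra factor $\varphi(t_1\cdots t_n)$. If $\varphi$ is invariant under squares of units, it also preserves $K$-invariance.

Let $1_j$ be the indicator function of $\operatorname{val}=j$, and put
$$\Gamma_d=\sum_{i+j=2d,\ \ i,j\ge-n}Q^{\phi1_i}Q^{1_j}.$$
Let $V$ be $K$-invariant. Then $\Omega^0(\cdot,V)$ is invariant under squares of units. So in (4) with $\epsilon=0$ we may restrict every variable to valuation $\ge-1$. Using $\phi(\prod t_i')=\prod\phi(t_i')\prod_{i<l}(t_i',t_l')$, we obtain
$$\Omega^0(a,\Gamma_dV)=\iint\Omega^0(tt'a,V)\prod_i|t_it_i'|^{n-i}\Big(t_it_i',\,(-1)^{n-i}\prod_{l>i}a_lt_l'\Big)\phi(t_i')\psi(t_i+t_i')\,dt\,dt'.$$
The domain is compact: all valuations are $\geq-1$ and their sum is $2d$.

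Apply Lemma 5 to $(t_1,t_1')$. This replaces $t_1t_1'$ by a square, so the first Hilbert symbol disappears. The lemma now applies to $(t_2,t_2')$, and so on. The result is
$$\Omega^0(a,\Gamma_dV)=\int_{\operatorname{val}(r_1\cdots r_n)=d,\ \operatorname{val}r_i\ge-1}\Omega^0(r^2a,V)\prod_i|r_i|^{2(n-i)}\psi(2r_i)\,dr .$$
Put $y_i=q^{-(n-1)/2}z_i$. As a Laurent series, $\int\psi(2r)y^{\operatorname{val}r}dr=(1-y^{-1})/(1-y/q)$. So $\Gamma_d$ acts on $\Omega^0$ by the degree $d$ part of
$$\prod_i\frac{1-y_i^{-1}}{1-y_i/q}.$$
By Lemma 4, $\Gamma_d$ equals the corresponding Hecke operator on both $\mathcal X^K$ and $\mathcal W^K$. Since $\Gamma_d$ preserves matching, all these homogeneous parts lie in $\mathcal A$.

Multiplying by $\prod(-y_i)$, we see that $\mathcal A$ contains the homogeneous parts of $\prod(1-y_i)/(1-y_i/q)$. It then contains those of the logarithm, namely $\frac{q^{-k}-1}{k}\sum_iy_i^k$ for $k\geq 1$. So $\mathcal A$ contains every symmetric Laurent polynomial. ∎

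## 6. The unit element

By Proposition 6, Theorem B reduces to $\Phi_0\leftrightarrow W_0$. Let $B$ be the indicator function of $\mathrm{Sym}_n(\mathcal O)$. Let $B_k\in\mathcal X^K$ be its part of *degree* $k$, meaning $\operatorname{val}\det=k$. Thus $B_0=\Phi_0$. We will match $B_k$ for large $k$ and then descend to $k=0$.

### 6.1. A Hecke recursion

Let $L_0=\mathcal O^n$. For $K$-invariant $\Phi$ write $\Phi(x|gL_0)=\Phi({}^tgxg)$. Define Hecke operators
$$(\mu_j\Phi)(x)=(-1)^jq^{j(j-1)/2}\sum_{L_0\subset L\subset\varpi^{-1}L_0,\ [L:L_0]=q^j}\Phi(x|L),\qquad\mu=\sum_{j=0}^n\mu_j .$$
The operator $\mu_j$ raises degree by $2j$, and $\mu_n$ is invertible. Let $\omega_j=(0,\dots,0,1,\dots,1)$ with $j$ ones, and put
$$\beta_{2r}=(-\eta(-1))^rq^{r(r-1)},\qquad\beta_{2r+1}=(-1)^rq^{r^2}.$$

**Lemma 7.** *The function $\mu B$ on $X$ is supported where $x$ and $\varpi x^{-1}$ are integral, hence in degrees $0,\dots,n$. For $\lambda\in\Lambda$, $I(\varpi^\lambda,\mu B)$ equals $\beta_j$ if $\lambda=\omega_j$, and is $0$ otherwise.*

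*Proof.* Give a $d$-dimensional $\mathbb F_q$-space the weight $(-1)^dq^{d(d-1)/2}$. If it contains $y_0\neq0$, its weight cancels the total weight of its $q^{d-1}$ hyperplanes not containing $y_0$.

If $x$ is not integral, every term of $\mu B(x)$ vanishes. Suppose $x$ is integral and $\varpi x^{-1}$ is not. Then an orthogonal basis of $L_0$ contains a vector $e$ with $x[e]\in\varpi^2\mathcal O$. A lattice $L$ in the sum is integral exactly when $L+\mathcal O\varpi^{-1}e$ is. So the terms cancel as above.

Suppose $x={}^tu\varpi^\lambda u$ lies in the support. The entries $x_{11}$ and $(x^{-1})_{nn}$ show that $\lambda=\omega_j$ for some $j$. The first $n-j$ rows of $u$ are integral by (O1). Let $u''$ be the lower right $j\times j$ block of $u$. The same block of $\varpi x^{-1}$ is $({}^tu''u'')^{-1}$, which is integral of determinant $1$. So $u''$ is integral by (O1). Hence $I(\varpi^{\omega_j},\mu B)=\mu B(\varpi^{\omega_j})$.

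This value is the total weight $\beta(M)$ of the totally isotropic subspaces of $M=(\mathbb F_q^j,\sum y_i^2)$. An anisotropic space has $\beta=1$. Otherwise fix an isotropic $y_0\neq 0$. The subspaces inside $y_0^\perp$ cancel.

Every other one, of dimension $d$, can be written in $q^{d-1}$ ways as $\langle y\rangle\oplus U'$. Here $y$ is isotropic with $y\cdot y_0=1$, and $U'$ is totally isotropic in $M'=\langle y,y_0\rangle^\perp$. There are $q^{j-2}$ such $y$, so $\beta(M)=-q^{j-2}\beta(M')$. The Witt index of $M$ is $\lfloor j/2\rfloor$, except that it is $r-1$ when $j=2r$ and $\eta(-1)^r=-1$. This gives $\beta(M)=\beta_j$. ∎

### 6.2. The degenerate base case

Let $n\ge2$ and $m=n-1$. On $\bar N$ define
$$\theta_k(\bar u)=\psi\Big(\sum_{i<m}\bar u_{i+1,i}+\varpi^k\bar u_{n,m}\Big),$$
and let $\theta_\infty$ omit the last term. For $a'\in T_m$ put
$$I_\infty(a')=\int_NB({}^tu\,\mathrm{diag}(a',0)\,u)\theta(u)^2du,$$
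$$J_\infty(a')=\iint f_0\big(\bar u\,s(a',\varpi^{-\operatorname{val}\det a'})\,u\big)\theta_\infty(\bar u)\theta(u)\,d\bar u\,du.$$

Let $u^\flat$ denote the first $m$ rows of $u\in N$. For $\lambda\in\Lambda_m$, let $\mathcal P_\lambda$ be the set of $u$ for which $\varpi^\lambda u^\flat$ is integral and has rank $m$ modulo $\varpi$. It is empty unless $\lambda_1\ge0$. In that case it is defined by
$$u_{il}\in\varpi^{-\lambda_i}\mathcal O\quad(l>i),\qquad\operatorname{val}u_{i,i+1}=-\lambda_i\ \text{ whenever }\lambda_i>0.\tag{7}$$

The next lemma is a one-row case of the Casselman–Shalika formula.

**Lemma 8.** *$I_\infty(a')=I(a',\mu B)$, where the right side is taken in rank $m$.*

*Proof.* Both sides have the form $\sum_LB(a'|L)\,w(L)$, summed over lattices $L\subset F^m$. On the left, $w(L)$ is the integral of $\theta^2$ over the $u\in N_n$ with $u^\flat\mathcal O^n=L$. On the right, it is the integral of $\theta^2$ times the weight of $L/uL_0$, over the $u\in N_m$ with $\varpi L\subset uL_0\subset L$.

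Both functions satisfy $w(uL)=\theta(u)^2w(L)$ for $u\in N_m$. So it suffices to compare them at $L=\varpi^{-\lambda}L_0$ with $\lambda\in\Lambda_m$.

The first is $\int_{\mathcal P_\lambda}\theta^2$. By (7) it equals $(-1)^jq^{j(j-1)/2}$ if $\lambda=\omega_j$, and $0$ otherwise. For the second, $\varpi^\lambda u$ and $\varpi u^{-1}\varpi^{-\lambda}$ must be integral. This holds exactly when $\lambda=\omega_j$ and $u\in N_m(\mathcal O)$, so the value is the same. ∎

Since $\tau_n(a)$ does not involve $a_n$, we write it as $\tau_n(a')$. It equals $\tau_m(a')|\det a'|^{1/2}\gamma(a')$.

**Lemma 9.** *We have $\tau_n(a')J_\infty(a')=\tau_m(a')J(a',E)$, where*
$$E=\sum_{j=0}^m\beta_j\,\tau_m(\varpi^{\omega_j})^{-1}W_{\omega_j}\in\mathcal W_m^K.$$

*Proof.* Let $U=U_m\subset N$ be the last-column subgroup. Put $D(g)=\int_{\bar U}f_0(\bar ug)d\bar u$. This is the genuine function that is $1$ on $\bar UK$ and zero off $\pm\bar UK$. It is left invariant under $K_m$. For $g\in\tilde G_m$ put
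$$f'(g)=\int_UD\big(e_n(\varpi^{-\operatorname{val}\det g})\,g\,u\big)\theta(u)du,\qquad f''(g)=|\det g|^{1/2}\gamma(\det g)f'(g^*).$$
These have compact support in each degree, and $J_\infty(a')=J(a',f')$.

For $k\in K_m$ the block commutator gives $f'(kg)=(\det k,\det g)f'(g)$. Hence $f''$ is right $K_m$-invariant. Since $s(a')^*=\prod_{i<l}(a_i,a_l)s(a')$, we get
$$J(a',f'')=|\det a'|^{1/2}\gamma(a')J_\infty(a').$$
It remains to show $W_{f''}=E$. For $\lambda\in\Lambda_m$ and $b=(\varpi^\lambda,\varpi^{-|\lambda|})$, the definitions give
$$W_{f''}(s(\varpi^\lambda))=q^{-|\lambda|/2}\prod_i\gamma(\varpi^{\lambda_i})\int_{\mathcal P_\lambda}D(s(b)u)\theta(u)\,du.\tag{8}$$
Rows with $\lambda_i=0$ can be cleared by right multiplication by $N(\mathcal O)$, and they contribute volume $1$. Passing to the lower block, we may assume that all $\lambda_i>0$.

For $i=1,2,\dots$ in turn, use column $i+1$ to clear the later entries of row $i$. This is again right multiplication by $N(\mathcal O)$. It makes $u$ bidiagonal and preserves the units $\zeta_i=(\varpi^{\lambda_i}u_{i,i+1})^{-1}$ modulo $\varpi$.

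For such a bidiagonal $u$, put $t_i=1/u_{i,i+1}$ for $i\le m$, $t_n=b_n$, and $c_i=t_1\cdots t_i$. Iterating Lemma 1 gives
$$C(c)=\prod_i(t_i,-1)^{n-i}\cdot\bar v\,s(t)\,u,$$
where $\bar v\in\bar N$ has entries $\pm c_l/c_i$. Here $C(c)\in K$ and $\bar v\in\bar U\bar N_m(\mathcal O)$. So $D(s(t)u)=\prod_i(t_i,-1)^{n-i}$. Since $s(\zeta,1)s(b)=\prod_{i<l}(\zeta_i,b_l)s(t)$, we conclude that on all of $\mathcal P_\lambda$
$$D(s(b)u)=\prod_{i\le m}\eta(\zeta_i)^{\lambda_1+\dots+\lambda_i}\,\eta(-1)^{\lambda_i(n-i)} .$$

By (7), the integral in (8) is now a volume times a product of Gauss integrals. It vanishes if some $\lambda_i\ge2$. Write $\gamma_0=\gamma(\varpi)$, so that $\gamma_0^2=\eta(-1)$. For $\lambda=\omega_j$, the value of (8) is
$$q^{-j/2}\gamma_0^{\,j}\cdot q^{j(j-1)/2}\cdot\gamma_0^{\,j(j+1)}\cdot(q^{1/2}\gamma_0)^{\lceil j/2\rceil}(-1)^{\lfloor j/2\rfloor}.$$
Multiply this by $\tau_m(\varpi^{\omega_j})=(q^{-1/2}\gamma_0)^{j(j-1)/2}$. The product is
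$$(-1)^rq^{r(r-1)}\gamma_0^{\,6r^2+4r}\quad(j=2r),\qquad(-1)^rq^{r^2}\gamma_0^{\,6r^2+10r+4}\quad(j=2r+1).$$
In both cases this equals $\beta_j$. ∎

**Lemma 10.** *For all large $k$ and all $a=(a',a_n)$ of degree $k$,*
$$I(a,B_k)=I_\infty(a'),\qquad J(a,W_{(0,\dots,0,k)})=J_\infty(a').$$

*Proof.* We have $W_{(0,\dots,0,k)}(g)=\int f_0(\bar u\,e_n(\varpi^{-k})g)\theta_k(\bar u)d\bar u$. Hence
$$J(a,W_{(0,\dots,0,k)})=\iint f_0\big(\bar u\,s(a',\varpi^{-k}a_n)\,u\big)\theta_k(\bar u)\theta(u)\,d\bar u\,du.$$

Suppose $\operatorname{val}\det a'\le k$. Then $a_n\in\mathcal O$, which gives the first identity. By (O1), $\theta_k=\theta_\infty$ on the support of the last integrand. The unit part of $a_n$ can be moved to the left and absorbed in $K$. This gives the second identity.

Suppose $\operatorname{val}\det a'>k\ge m$. The right sides vanish by Lemmas 7–9. We show that the left sides vanish when $k$ is large.

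A symmetric matrix $x$ with $\Delta_m(x)=\Delta_n(x)=0$ kills some $y\ne0$ with $y_n=0$. This is clear in corank $\geq2$. In corank $1$ it holds because the adjugate of $x$ is a nonzero multiple of $y\,{}^ty$, for $y$ spanning the kernel. Let $y_i$ be the last nonzero coordinate of $y$. The elements $u=1+t\,y\,{}^t\varepsilon_{i+1}\in N$ fix $x$, and $\theta^2$ is nontrivial on them.

So no such $x$ is relevant. By (O3), $B$ has the same orbital integrals as a function supported where $\max(|\Delta_m|,|\Delta_n|)$ is bounded below. Thus $I(a,B_k)=0$ for large $k$.

Similarly, if $g\in G$ and $\Delta_m(g)=0$, there is $y\neq0$ with $y_n=0$ and $gy\in F\varepsilon_n$. For $u$ as above, $gug^{-1}\in\bar U$. So $g$ is not relevant for $\theta_\infty\otimes\theta$. Apply (O3) to $f_0$ with this character.

Only finitely many elements of $\bar N$ occur in the subtracted terms, and $\theta_k=\theta_\infty$ on them for large $k$. So for all large $k$ we may replace $f_0$ by one fixed function supported where $|\Delta_m|$ is bounded below. The second left side therefore vanishes too. ∎

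### 6.3. Proof of Theorem B

We prove the following statement by induction on $n$:

$(\mathrm P_n)$ *Every $B_k$, $k\ge0$, matches some element of $\mathcal W^K$.*

For $n=1$, $B_k\leftrightarrow W_{(k)}$. Let $n\geq2$ and assume $(\mathrm P_m)$, where $m=n-1$.

By Proposition 6 and Lemma 7, the function $\mu B$ in rank $m$ matches some $E'\in\mathcal W_m^K$. For $\lambda\in\Lambda_m$, Lemma 4(a) shows that $J(\varpi^\lambda,W_{\omega_j})$ is $1$ if $\lambda=\omega_j$ and $0$ otherwise. So by Lemma 7, $J(\varpi^\lambda,E')=J(\varpi^\lambda,E)$ for all $\lambda\in\Lambda_m$. Hence $E'=E$, again by Lemma 4(a).

Lemmas 8 and 9 now give $I_\infty=\tau_nJ_\infty$. By Lemma 10, in rank $n$,
$$B_k\leftrightarrow W_{(0,\dots,0,k)}\qquad\text{for all large }k.$$
For $k\ge0$, the part of $\mu B$ of degree $k+2n$ vanishes by Lemma 7. That is,
$$B_k=-\mu_n^{-1}\sum_{j<n}\mu_jB_{k+2(n-j)}.$$
Proposition 6 and descending induction on $k$ prove $(\mathrm P_n)$.

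In particular $\Phi_0=B_0$ matches some $W\in\mathcal W^K$. For $\lambda\in\Lambda$, both $I(\varpi^\lambda,\Phi_0)$ and $J(\varpi^\lambda,W_0)$ equal $1$ if $\lambda=0$ and $0$ otherwise. Lemma 4(a) gives $W=W_0=W_{f_0}$. Thus $\Phi_0\leftrightarrow f_0$, and Proposition 6 gives $h\Phi_0\leftrightarrow\tilde hf_0$ for every $h$. ∎
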